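# Quantum percolation in the plane. Absence of absolutely continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the adjacency operator of Bernoulli bond or site percolation on $\mathbb Z^2$. We prove that for every $p<1$ its spectrum is almost surely purely singular. The result covers all energies and arbitrarily small densities of defects, and no continuous randomness is added to the model. We show that at almost every energy dangling clusters imitate a Cauchy potential with an error smaller than any fixed power of their density. We combine this with a probabilistic observability estimate and a comparison of conductivities on a sequence of scales.

## 1. Introduction

The scaling theory of localization [1] predicts that a planar medium described by a real random Hamiltonian has no extended states, however weak the disorder and whatever its microscopic form. Rigorous results are much more sensitive to the way in which the randomness enters.

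Borisov, Golovina and Veselić [5] ask which local building blocks of a random Hamiltonian produce localization. They treat weak perturbations that need not be potentials or depend monotonically on the random variables, and they allow discrete distributions. They obtain an initial length scale estimate near the bottom of the spectrum. The sequel [6] proves localization at an expanded spectral edge by means of a Wegner estimate.

We study the spectral type at all energies for a basic lattice model with the same difficulties. Let $\omega_{uv}$, indexed by the edges of $\mathbb Z^2$, be independent, equal to $1$ with probability $p$ and to $0$ otherwise. Put
$$H=\sum_{\{u,v\}}\omega_{uv}\big(\delta_u\delta_v^{\top}+\delta_v\delta_u^{\top}\big).$$
The building blocks are sign-indefinite, the variables take two values, and the disorder is weak when $p$ is close to one. Our main result is that **for every $p<1$, almost surely $H$ has no absolutely continuous spectrum**. The same holds for site percolation.

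The proof temporarily replaces rare dangling clusters by absorbing leads. Closing a lead with a Cauchy distributed value does not increase the mean conductance. Clusters of a given size imitate this value only with finite precision, so we pass to larger and rarer clusters as the length scale grows. The conductivity then grows more slowly than the logarithm of the scale. In two dimensions this suffices to stop all flux to infinity.

### History and earlier results

*Quantum percolation.* Finitely supported eigenfunctions produce a dense set of jumps of the integrated density of states, even on the infinite cluster [10, 21]. Thus the usual Wegner estimate is false. Bordenave, Sen and Virág [4] showed that the density of states of supercritical planar bond percolation also has a continuous part. This does not determine the spectral type. On trees absolutely continuous spectrum does occur; see [3] and the recent work [2].

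Whether extended states exist on $\mathbb Z^2$ for some $p<1$ has long been disputed in physics. Series expansions [11] and simulations [20] have been read as evidence that they do, against [1]. Our theorem answers the question negatively when extended states are understood as absolutely continuous spectrum.

*Discrete disorder.* For Bernoulli potentials in dimension at least two, localization near the spectral edge is due to Bourgain and Kenig [7] in the continuum, Ding and Smart [12] on $\mathbb Z^2$, and Li, Liu and Zhang [18] on lattices of general dimension. These methods need an initial length scale estimate and do not reach the bulk at weak disorder.

*All energies in the plane.* The closest earlier work is the preprint [19] by OpenAI, which proves pure point spectrum for the Anderson model on $\mathbb Z^2$ with uniformly distributed potentials. We take from it the strategy of placing a hierarchy of absorbing ports at rare local configurations and closing them with nearly Cauchy values. The closing inequality, Lemma 6.1 below, and the use of logarithmic test functions also appear there. The ports are the voltage probes of Büttiker [9]. The local estimates of [19] use the density of the potential at each site, which is unavailable here. Our proof does not depend on the results of [19].

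### Innovations

- We exclude absolutely continuous spectrum at all energies for a planar model with two-valued, arbitrarily dilute disorder.
- We extract continuous randomness from discrete geometry at subpolynomial cost. Enclosing a region costs only its perimeter, while its entropy grows faster. The projection theorem of Gan, Guo and Wang [13] converts this entropy into precision at almost every energy.
- We prove an observability estimate for sparse ports with polynomial constants, although unique continuation fails on percolation clusters.
- We show how to average over the energy even though the selection of the ports depends on the energy.

## 2. Formulation of problem and main results

Fix $p\in(0,1)$. In the *bond model* each edge of $\mathbb Z^2$ is open independently with probability $p$. In the *site model* each site is open independently with probability $p$, and an edge is open if both its ends are. In both cases $H$ is the adjacency operator of the open edges in $\ell^2(\mathbb Z^2)$. Put $G(u,v;z)=\langle\delta_u,(H-z)^{-1}\delta_v\rangle$.

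**Theorem 2.1.** *In both models and for every $p\in(0,1)$, almost surely $H$ has no absolutely continuous spectrum. Equivalently, almost surely $\operatorname{Im}G(u,v;E+i0)=0$ for all $u,v$ and almost all $E\in\mathbb R$.*

For $p\le p_c$ all clusters are finite and there is nothing to prove. From now on $p>p_c$. Rectangles of fixed aspect ratio are then crossed by open paths with probability tending to one as their size grows. For both facts see [17]. Since $\|H\|\le4$, we consider only transcendental $E\in(-4,4)$.

We write $\Lambda_\rho(a)=\{x:|x-a|_\infty\le\rho\}$, $\Lambda_\rho=\Lambda_\rho(0)$ and $\partial\Lambda_\rho=\Lambda_{\rho+1}\setminus\Lambda_\rho$. The product $y\cdot\psi$ is bilinear, and $\kappa$ is the Cauchy distribution $dx/(\pi(1+x^2))$.

Let $s$ be a large odd integer. The *blocks* are the squares $\Lambda_{(s-1)/2}(a)$, $a\in s\mathbb Z^2$. The *core* of a block is $\Lambda_{(s-3)/2}(a)$ without its four corners. The rest of the block is its *frame*. A block has at most $4s$ *gates*, each with a *root* and a *gate vector* $y$.

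- In the bond model a gate is an edge from the core to a frame site $u$. Its root is the end in the core, and $y=\delta_u$.
- In the site model a gate is a core site adjacent to the frame. It is its own root, and $y$ is the indicator of the set of its open frame neighbours.

Condition a block to have exactly one, specified, open gate. We add an auxiliary *noise of size $\delta$*: choose four core sites independently and uniformly, and subtract at them independent potentials uniform on $[0,\delta]$. Let $m(E)$ be the diagonal Green function, at the root, of the root's cluster inside the core. Let $\nu_E$ be its law. Eliminating this cluster by a Schur complement adds $-m(E)yy^\top$ to the operator on the frame.

**Theorem 2.2.** *There is an integer $c_1=c_1(p)$ with the following property. Fix any $B\in\mathbb N$ and put*
$$\theta=e^{-c_1s},\qquad \delta=\theta^B .$$
*For almost every $E\in(-4,4)$ and all sufficiently large odd $s$, we have $\nu_E\ge\theta\kappa$ for every gate.*

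The essential point is that $B$ is arbitrary. We take $c_1$ so large that the events "no gate is open" and "only this gate is open" each have probability at least $\theta$. We also put $\eta=e^{-1/\theta}$.

Suppose that $\nu_E\ge\theta\kappa$ for every gate. Mark the blocks independently with probability $\theta$. A marked block with no open gate is *sealed*. A marked block with exactly one open gate receives noise. It is declared a *port* with probability $\theta\,(d\kappa/d\nu_E)(m)$, and *loaded* otherwise. Thus such a block is a port with probability $\theta$. The value $m$ has law $\kappa$ at a port, and law
$$\tilde\nu_E=(\nu_E-\theta\kappa)/(1-\theta)\tag{2.1}$$
at a loaded block.

Define a real self-adjoint operator $M$ from $H-E$ as follows. Cut off the cores of all sealed, loaded and port blocks, and let $M$ be the identity on these cores. Then add $-myy^\top$ for each loaded block. Label the ports by their centres $a$, and let $Y$ have the vectors $y_a$ of their open gates as columns. Set
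$$\mathcal H_s=M-iYY^\top .$$

We need two variants, each agreeing with $\mathcal H_s$ outside a set $D$.

- In $\mathcal H_s^0$ the central block $D$ is left unmodified, and a port with $y_0=\delta_0$ is added.
- In $\mathcal H_{s,As}$, where $A$ is odd, we carry out the construction with side $As$, using independent marks. The set $D$ is the union of its marked blocks. Outside $D$ we carry out the construction with side $s$.

For $\mathcal H_s$ itself, $D=\emptyset$. The next result replaces the Combes–Thomas estimate at energies inside the spectrum.

**Theorem 2.3.** *There is an absolute integer $c_2\ge100$ with the following property. Put $\ell=\theta^{-c_2}$, and fix $B$ and an odd $A\ge5c_2$. For almost every $E$ and all large odd $s$, let $\mathcal H$ be any of the three operators and let $a\in s\mathbb Z^2$. With probability at least $1-\sqrt\eta$, if $a$ is a port, there is $\psi$ with*
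$$\operatorname{supp}\psi\subset\Lambda_{\ell/2}(a),\qquad\|\mathcal H\psi-y_a\|\le2\sqrt\eta .$$
*For $\mathcal H_s$ the choice $\psi=\psi_a$ can be made measurable and covariant under $s\mathbb Z^2$.*

Set $\psi_a=0$ if $a$ is not a port or the exceptional event occurs. We define the conductivity at block size $s$ by
$$\sigma_s=s^{-2}\,\mathbb E\sum_{\text{ports }b}|b|^2\min\{1,\,4|y_b\cdot\psi_0|^2\}<\infty .$$

**Theorem 2.4.** *There is an absolute constant $c_3\ge1$ with the following property. Fix an odd $A\ge5c_2$ and let $B=100Ac_2$. For almost every $E$ and all large odd $s$,*
$$\sigma_{As}\le c_3(\sigma_s+1),\tag{2.2}$$
$$\mathbb E\,\frac{4\operatorname{Im}G(0,0;E+i0)}{|1-iG(0,0;E+i0)|^2}\le\frac{c_3\sigma_s}{\log\ell}+\frac1\ell .\tag{2.3}$$

The left side of (2.3) refers to the original operator, without noise or ports.

**Remark 2.5.** We do not exclude singular continuous spectrum. The proof also needs perfectly reflecting defects, so it does not cover Bernoulli potentials of finite height or the layer operators of [5].

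Section 3 lists further models to which the result applies. Theorem 2.2 is proved in Section 4 and Theorem 2.3 in Section 5. Section 6 contains the proofs of Theorems 2.4 and 2.1.

## 3. Examples covered by the main theorem

### 3.1. The infinite cluster

Each cluster reduces $H$. Hence the adjacency operator of the infinite cluster has purely singular spectrum for every $p\in(p_c,1)$, whereas at $p=1$ its spectrum is purely absolutely continuous.

### 3.2. Hard impurities

On the open sites, $4-H$ in the site model is the Anderson Hamiltonian $-\Delta+V$ with independent $V(u)\in\{0,+\infty\}$. It has no absolutely continuous spectrum at any positive density of impurities.

### 3.3. A network of quantum wires

Consider $-d^2/dx^2$ on the square metric grid with unit edges. Impose Kirchhoff conditions at open sites and Dirichlet conditions at closed sites.

Let $f$ be real and compactly supported. Solving the equation on each edge expresses the resolvent form of $f$ at $k^2$ as
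$$r(k)-\frac{\sin k}{k}\,F(k)\cdot(H-4\cos k)^{-1}F(k).$$
Here $r$ is the resolvent form of the decoupled Dirichlet edges and $F$ is finitely supported. Both are analytic off $\pi\mathbb Z$ and real for real $k$. By Theorem 2.1 the boundary values are real almost everywhere. So this continuum operator almost surely has no absolutely continuous spectrum.

## 4. Lower bound for the law of a dangling cluster

In this section we prove Theorem 2.2.

### 4.1. Pendants and links

A *pendant* is a finite connected subgraph $\mathfrak g$ of $\mathbb Z^2$ with root $0$, all of whose other vertices lie in $\{x_2\ge1\}$. In the site model it must be an induced subgraph. Its *weight* $w(\mathfrak g)$ is the probability that the open cluster of $0$ equals $\mathfrak g$. Its Green function at the root is
$$m(\mathfrak g;z)=-\sum_{j\ge0}W_jz^{-j-1}\qquad(|z|>4),$$
where $W_j$ counts the closed walks of length $j$ at the root.

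A *comb* consists of a vertical path starting at $0$, the *backbone*, and pendants rotated by $\pm\pi/2$. The root of each pendant is joined to the backbone by a horizontal edge. We always keep the pendants at mutual distance at least two and inside $\{x_2\ge1\}$. The comb is then itself a pendant. If its backbone has $n$ vertices, then
$$w(\text{comb})\ge c(p)^n\prod_iw(\mathfrak g_i).\tag{4.1}$$

Put $J(x)=-1/(z+x)$. By the Schur formula, the Green function of the part of a comb starting at a backbone vertex $v$ is $J(x)$. Here $x$ is the sum of the Green functions of the part starting at the next vertex and of the pendants attached at $v$. Noise subtracted at $v$ is added to $x$. In particular, a segment of a comb acts as a Möbius map.

**Lemma 4.1.** *For almost every $E\in(-4,4)$ there is a family of comb segments, called links, whose maps at $z=E$ are dense in $PSL_2(\mathbb R)$. Links carry pendants only on the left and can be concatenated freely.*

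*Proof.* Fix $n\ge1$ and let $\mathfrak g_k$ be the graph induced on $\{0\}\cup([-n,n]\times[1,k])$. As $k\to\infty$, its Green function converges in the upper half-plane to that of the infinite graph, $m_\infty$. Separation of variables gives $\operatorname{Im}m_\infty(E+i0)>0$ for $|E|<2+2\cos\frac\pi{2n+2}$.

We use a value distribution argument as in [8]. Let $h_I$ be the harmonic measure of an open interval $I$. The bounded harmonic functions $h_I(m(\mathfrak g_k;z))$ converge pointwise. Hence their boundary values $\mathbf 1_I(m(\mathfrak g_k;E))$ converge weak-$*$ to $h_I(m_\infty(E+i0))$, which is positive in the above range. Taking all rational $I$, we see that the numbers $X=m(\mathfrak g_k;E)$ are dense in $\mathbb R$ for almost every $E$ in that range. The ranges exhaust $(-4,4)$ as $n\to\infty$.

Attach $\mathfrak g_k$ on the left at the middle of a segment with $2n+3$ vertices. Its map is $J^{n+2}T_XJ^{n+1}$, where $T_X(x)=x+X$. A link consists of three such segments.

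Since $E$ is transcendental, $J^{2n+3}$ does not fix $\infty$. Therefore the lower left entry of $J^{2n+3}T_{X_2}J^{2n+3}$ is a nonconstant affine function of $X_2$. Multiplying on both sides by translations gives every matrix with a prescribed nonzero lower left entry. Density follows. $\square$

### 4.2. Chambers with large entropy

The *type* of a pendant in $[-R,R]\times[0,3R]$ is the vector $(W_0,\dots,W_{6R})$.

**Lemma 4.2.** *There is $C=C(p)$ such that for every $h\in\mathbb N$ and all large $R$ there is a probability measure $\lambda$ on pendants in $[-R,R]\times[0,3R]$ with $\lambda\le e^{CR}w$, under which each type has probability at most $e^{-hR}$.*

*Proof.* Consider the cluster of $0$ for percolation restricted to $\{0\}\cup([-R,R]\times[1,3R])$. Let $\mathcal A$ be the following event: the root and the row $x_2=1$ form a fully open subgraph, and $k$ disjoint open paths join this row to the top row. Dividing the rectangle into $k$ vertical strips shows that $\mathbb P(\mathcal A)\ge\frac12p^{2R+2}$ for $R\ge R(k)$.

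Let $\lambda$ be the law of the cluster given $\mathcal A$. Closing the boundary of the region costs a factor $e^{-CR}$. Hence $\lambda\le e^{CR}w$, with $C$ independent of $k$.

Explore the cluster under the unconditioned law by graph distance from the root. At step $r$ reveal the unexamined edges, or sites, leading out of the sphere of radius $r-1$. Since the graph is bipartite, the ball of radius $r-1$ is known before this step. If $N_v$ is the number of geodesics from the root to $v$, then
$$W_{2r}=\sum_{\operatorname{dist}(0,v)=r}N_v^2+(\text{a function of the ball of radius }r-1).$$

This is strictly increasing in each newly revealed variable, so its level sets are antichains. If there are $n$ new variables, the LYM inequality bounds the probability of an antichain by $\max_j\binom njp^j(1-p)^{n-j}\le Cn^{-1/2}$.

On $\mathcal A$, each of the $k$ paths meets every sphere of radius $r\in(R+1,3R]$, so $n\ge k$ at these steps. Thus $\mathcal A$ and a given type occur together with probability at most $(Ck^{-1/2})^R$. Divide by $\mathbb P(\mathcal A)$ and take $k$ large. $\square$

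We call these pendants *chambers*.

### 4.3. Restricted projections

Identify $\mathbb R^{K+1}$ with the real polynomials of degree at most $K$. We use the discretized restricted projection theorem of Gan, Guo and Wang [13, Theorem 2.1], in the case of one-dimensional projections along the moment curve.

**Theorem 4.3** ([13]). *Given $K$, $C_0$ and $\varepsilon>0$, there is $\beta>0$ such that the following holds for small $\delta$. Let $\mu$ be a measure of mass at least $1/C_0$ on the ball of radius $C_0$ in $\mathbb R^{K+1}$, giving every ball of radius $r$ mass at most $C_0r$. Let $\Theta\subset[0,1]$ be $\delta$-separated, and let $\mathcal W$ be a family of slabs $\{f:|f(t)-c|\le\delta\}$ with $t\in\Theta$, $c\in\mathbb R$. If every point of $\operatorname{supp}\mu$ lies in slabs of $\mathcal W$ for at least $\delta^{\beta-1}$ values of $t$, then $|\mathcal W|\ge\delta^{-2+\varepsilon}$.*

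**Corollary 4.4.** *Given $K$ and $\varepsilon>0$, there is $\beta'>0$ such that the following holds for small $\delta$ and all $\Gamma\ge1$. Let $\mu$ be a probability measure on the ball of radius $2$ that gives balls of radius $r\ge\delta$ mass at most $\Gamma r$. Then for $t\in[0,1]$ outside a set of measure $\delta^{\beta'}$, there is a restriction of $\mu$ of mass at least $\frac12$ whose image under $f\mapsto f(t)$ gives each interval $[j\delta,(j+1)\delta)$ mass at most $\Gamma\delta^{1-\varepsilon}$.*

*Proof.* Call an interval heavy for $t$ if its mass exceeds $\Gamma\delta^{1-\varepsilon}$. There are at most $\delta^{\varepsilon-1}/\Gamma$ of them. Call $t$ bad if they carry more than half of the mass.

Add to $f$ the term $ut^{K+1}$, with $u$ independent and uniform on $\lceil\Gamma\rceil$ equally spaced points of $[0,1)$. Then convolve with the uniform measure on a $\delta$-ball. The resulting measure $\mu'$ on $\mathbb R^{K+2}$ gives every ball of radius $r$ mass at most $Cr$. For each bad $t$, half of $\mu'$ is covered by $C\delta^{\varepsilon-1}$ slabs.

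Take $\beta$ from Theorem 4.3 for $K+1$ and $\varepsilon/2$, and let $\beta'=\beta/2$. If the bad set has measure greater than $\delta^{\beta'}$, it contains a $\delta$-separated set $\Theta$ with at least $\frac12\delta^{\beta'-1}$ points. The polynomials covered for at least a quarter of the $t\in\Theta$ form a closed set of $\mu'$-mass at least $\frac14$. There are only $C\delta^{\varepsilon-2}$ slabs in all, contradicting the theorem. $\square$

### 4.4. Chains of chambers

**Lemma 4.5.** *For almost every $E\in(-4,4)$ and every $\varepsilon>0$ there is $C_*$ such that the following holds for all large integers $N$, with $\delta=e^{-N}$. There is a probability measure $\pi\le e^{\varepsilon N}w$ on pendants in $[-C_*,C_*]\times[0,\varepsilon N]$ under which $m(\mathfrak g;E)\in[-1,1]$ and*
$$\pi\{m(\mathfrak g;E)\in I\}\le e^{\varepsilon N}\delta\quad\text{for every interval $I$ of length }\delta .$$

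*Proof.* Fix $\varepsilon$. It suffices to show that almost every $E_0$ has a neighbourhood in which almost every $E$ has the property.

*Step 1: construction.* Let $X_a(z)$ be the Green function of a chamber $a$. It has $O(R^2)$ poles and is bounded by the inverse distance to them. Hence
$$\int\lambda\{|X_a(E)|>e^R\}\,dE\le CR^2e^{-R}.$$
So for almost every $E_0$, every $h$ and all large $R$, a quarter of the mass of $\lambda$ has $X_a(E_0)\in[0,e^R]$, or a quarter has $X_a(E_0)\in[-e^R,0]$.

Before choosing $h$ and $R$, fix links whose maps at $E_0$ are close to $x\mapsto-1/(x\pm4)$. The two cases are symmetric. We treat the first, and write $g$ for the link with the plus sign. Condition $\lambda$ on $X_a(E_0)\in[0,e^R]$. Each type now has probability at most $\tau=4e^{-hR}$.

For a word $\mathbf a=a_1\dots a_n$ of chambers, form a comb from $n+1$ groups of $R$ links $g$. Attach $a_j$ on the right at the last vertex of the $j$-th group. With $\mathbf a'=a_2\dots a_n$, the Green function satisfies
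$$m_{\mathbf a}=g^R(X_{a_1}+m_{\mathbf a'}),\qquad m_\emptyset=g^R(0).$$

Choose a small complex disc $\Delta$ about $E_0$. For $z\in\Delta$ we have $\operatorname{Re}X_a\ge-1$ and $|X_a|\le2e^R$. Also $g$ maps $\{\operatorname{Re}x\ge-2\}$ into the unit disc, and $|g'(x)|\ge c(1+|x|)^{-2}$. Thus all $m_{\mathbf a}$ are analytic and bounded by $1$ on $\Delta$. Möbius maps satisfy $|f(x)-f(x')|^2=|f'(x)f'(x')|\,|x-x'|^2$, so
$$|g^R(X_a+x)-g^R(X_a+x')|\ge e^{-C'R}|x-x'|\qquad(|x|,|x'|\le1)\tag{4.2}$$
with an absolute constant $C'$.

Let the letters be independent with law $\lambda$, and let $n$ be the least integer with $\tau^n\le\delta$. By (4.1), the law of the comb is at most $e^{C''R(n+1)}w$. Its length is at most $C''R(n+1)$ and its width is independent of $N$. Here $C''$ does not depend on $h$ or $R$. Fix $h$, and then $R$, so large that $2\tau e^{C'R}\le1$ and $C''R(n+1)\le\varepsilon N/2$ for large $N$.

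*Step 2: separation.* Fix a compact real interval $I_0\subset\Delta$ about $E_0$. We claim that there are $c>0$ and $k_0$ such that
$$\sup_I|m_{\mathbf a}-m_{\mathbf b}|\ge c|I|^{k_0}\tag{4.3}$$
for all short intervals $I\subset I_0$ and all words, of any length, whose first letters have different types. This is transversality of finite order, as in [15].

The combs of all words agree within distance $3R$ of the root. Hence $X_{a_1}+m_{\mathbf a'}$ and $X_{b_1}+m_{\mathbf b'}$ differ by a nonzero integer in one of their first $6R+1$ Laurent coefficients. These functions form a normal family on the connected set $\Delta\cup(\mathbb C\setminus[-4,4])$, and the difference of coefficients persists in limits.

Since $g^R$ is injective, the closure of the set of differences $m_{\mathbf a}-m_{\mathbf b}$ is a compact family of analytic functions on $\Delta$ that does not contain zero. By compactness there is $k_0$ such that their jets of order $k_0$ are bounded away from zero on $I_0$. Taylor's formula gives (4.3).

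*Step 3: non-concentration of functions.* Put
$$\Psi_n(r)=\sup_F\mathbb P\{\sup\nolimits_I|m_{\mathbf a}-F|\le r\},$$
where $F$ ranges over all functions on $I$. If $2r<c|I|^{k_0}$, then by (4.3) all words in such an event have first letters of one type. By (4.2), two of them with the same first letter have tails within $2e^{C'R}r$ of each other. So $\Psi_n(r)\le\tau\Psi_{n-1}(2e^{C'R}r)$ in this range. Induction gives, for all $r$,
$$\Psi_n(r)\le\max\{\tau^n,\ 2r/(c|I|^{k_0})\}.\tag{4.4}$$

*Step 4: non-concentration of values.* Fix an integer $K\ge4k_0/\varepsilon$ and divide $I_0$ into intervals $I$ of length comparable to $\delta^{1/K}$. On each of them, rescaled to $[0,1]$, $m_{\mathbf a}$ is within $\delta$ of its Taylor polynomial of degree $K$. By (4.4), the law of this polynomial satisfies the hypothesis of Corollary 4.4 with $\Gamma=C\delta^{-\varepsilon/4}$.

Apply the corollary with $\varepsilon/4$ and normalize the resulting restriction of the law of the word. This gives $\pi$ for all $E\in I_0$ outside a set of measure $|I_0|e^{-\beta'N}$. The Borel–Cantelli lemma finishes the proof. $\square$

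### 4.5. Proof of Theorem 2.2

Let $N=Bc_1s$, so that $\delta=e^{-N}$. Fix $E$ as in Lemmas 4.1 and 4.5, and a small $\varepsilon$. Take four independent pendants with law $\pi$. Let $Z_1,\dots,Z_4$ be their Green functions, each increased by an independent variable uniform on $[0,\delta]$. Each $Z_j$ has a density $f_0\le e^{\varepsilon N}$ supported in $[-1,2]$.

Attach two of the pendants on opposite sides of the last vertex of a backbone, and the other two at an earlier vertex. Put the corresponding noise at these two vertices. Between them put a link, with $C_*+2$ bare vertices on either side. By Lemma 4.1 we can choose it, independently of $N$, so that the sum entering the earlier vertex is
$$Z=Z_3+Z_4+\phi(Z_1+Z_2),$$
where $\phi$ is a Möbius map close to $x\mapsto-1/(x+6)$. In particular $Z\in[-3,5]$.

Since $\partial_x\partial_{x'}\phi(x+x')\ne0$, Hörmander's $L^2$ estimate for oscillatory integral operators [16] gives
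$$\Big|\iint e^{i\xi\phi(x+x')}f_0(x)f_0(x')\,dx\,dx'\Big|\le C(1+|\xi|)^{-1/2}\|f_0\|_2^2 .$$
By Plancherel's theorem, the density $f$ of $Z$ satisfies $\int|\xi|^{1/2}|\hat f(\xi)|\,d\xi\le Ce^{2\varepsilon N}$. Thus $f$ is $\frac12$-Hölder with constant $Ce^{2\varepsilon N}$. Since $\max f\ge\frac18$, we have $f\ge\frac1{16}$ on an interval of length $e^{-5\varepsilon N}$ for large $N$.

Next we spread this interval over the projective line, with arc length $\kappa$. By Lemma 4.1 and compactness, there are $r_0>0$ and finitely many links, depending only on $E$, with two properties:

- Each arc of length at most $r_0$ is at least doubled in length by one of them.
- Each longer arc is mapped by two of them onto arcs that together cover the line.

Prefix to our comb $C_*+2$ bare vertices and then $O(\varepsilon N)$ of these links. We obtain two families of combs whose laws of the Green function, with noise, satisfy
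$$\mu_1+\mu_2\ge e^{-C_E\varepsilon N}\kappa .$$
In each family the law of the comb is at most $e^{C_E\varepsilon N}w$, and the diameter is at most $C_E\varepsilon N$. This holds for large $N$, with $C_E$ independent of $\varepsilon$. Choose $\varepsilon$ so that $C_E\varepsilon Bc_1\le\frac1{10}$.

Place the root of the comb at the centre of the block. Join it to the root of the given gate by a path that goes one step inward from that root, then along the second layer of the core to the middle of its bottom side, and then upward. Using the shorter way around the layer, this is an induced path of length $n\le3s$.

Given the state of the gates, the cluster equals this path together with a specified comb $\mathfrak g$ with probability at least $c(p)^sw(\mathfrak g)$. The noise falls on the required sites with probability at least $s^{-8}$. Finally, the path acts by $J^n$, which distorts $\kappa$ by at most $C^s$, uniformly for $|E|\le4$. Hence $\nu_E\ge e^{-C(p)s}\kappa$, where $C(p)$ is independent of $E$, $B$ and $c_1$. Any integer $c_1\ge C(p)$ works. $\square$

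## 5. Observability and Combes–Thomas type estimates

In this section we prove Theorem 2.3. Exponents denoted by $C$ are absolute, and $s$ is large. Recall that $s=O(\log(1/\theta))$.

### 5.1. Averaging over the energy

We need an auxiliary operator $M^\circ$. In each sealed block, resample the mark and all variables belonging to the core and gates, conditioned on the block not being sealed. Build $M^\circ$ from the result in the same way as $M$. Then $M^\circ$ is independent of the set of sealed blocks, and it agrees with $M$ outside them. Put $T=\theta^{-400}$.

**Lemma 5.1.** *For almost every $E$ and all large $s$, the following holds with probability at least $1-\theta$. For both $M$ and $M^\circ$, the compressions to all squares $\Lambda\subset\Lambda_{\theta^{-43}}$ have inverses of norm at most $T$, and $|m|\le T$ in all loaded blocks meeting these squares.*

*Proof.* Let $\mathcal E$ be the set of energies at which $\nu_E\ge\theta\kappa$ for every gate. The probabilities of the various kinds of block do not depend on $E\in\mathcal E$. Only the laws (2.1) do. We couple them monotonically.

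Write $m(E)=\tan\pi\alpha(E)$, with $\alpha$ continuous and $\alpha(-\infty)=0$. Then $\alpha$ is nondecreasing and at most $s^2$. Put
$$F_E(x)=\frac{\mathbb E\lfloor x-\alpha(E)\rfloor-\theta x}{1-\theta}.$$
This function is nonincreasing in $E$ and satisfies $F_E(x+1)=F_E(x)+1$. For $E\in\mathcal E$ it is nondecreasing in $x$, and its Stieltjes measure modulo $1$ is mapped to $\tilde\nu_E$ by $x\mapsto\tan\pi x$.

Let $t$ be uniform on $(0,1)$ and put $\tilde\alpha(E)=\inf\{x:F_E(x)\ge t\}$. Then $\tan\pi\tilde\alpha(E)$ has law $\tilde\nu_E$. Moreover $\tilde\alpha$ is nondecreasing on $\mathcal E$ and $|\tilde\alpha|\le3s^2$.

Use this coupling independently in the loaded blocks, and fix all random variables. The set $\mathcal E$ splits into at most $Cs^2|\Lambda|$ subsets, on each of which all loads meeting $\Lambda$ are nondecreasing. On such a subset every ordered eigenvalue of the compression, apart from the identity on the cut-off cores, decreases at rate at least one. It can therefore lie in $[-1/T,1/T]$ only on a set of diameter $2/T$. Hence
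$$\int_{\mathcal E}\mathbb P\{\|M_\Lambda^{-1}\|>T\}\,dE\le Cs^2|\Lambda|^2/T,$$
and likewise for $M^\circ$. Since $\tilde\nu_E\le2\nu_E$, we also have $\int_{\mathcal E}\tilde\nu_E\{|m|>T\}\,dE\le4s^2/T$.

There are at most $C\theta^{-129}$ squares, and $|\Lambda|^2\le C\theta^{-172}$. So the energies in $\mathcal E$ at which the failure probability exceeds $\theta$ have measure at most $\theta^{97}$. This is summable in $s$. Apply the Borel–Cantelli lemma and Theorem 2.2. $\square$

For $\rho\in s\mathbb N$, the contour $\partial\Lambda_\rho$ runs near the middle lines of the blocks and splits no gate vector. Thus, on the event of Lemma 5.1 and for $\rho\le\theta^{-43}$,
$$\|\psi\|_{\Lambda_\rho}\le T\big(\|M\psi\|_{\Lambda_\rho}+2\|\psi\|_{\partial\Lambda_\rho}\big).\tag{5.1}$$
The same holds for $M^\circ$, and for translates by $s\mathbb Z^2$ within the region of the lemma.

### 5.2. Random observations

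In this subsection functions are real. A quadratic form $q$ has *defect at most $d$ on $\Lambda$ with constant $P$* if $\|\psi\|_\Lambda^2\le Pq(\psi)$ on a subspace of codimension at most $d$.

The next lemma shows that random observations reduce the defect. Its determinant argument is known in learning theory as the elliptical potential argument. Related counts of volume and dimension appear in [18] and [14].

**Lemma 5.2.** *Let $8s\le8r\le\rho\le\theta^{-43}$ and $P\ge1$. Let $M$ be a fixed operator satisfying (5.1) for all radii in $s\mathbb N\cap[\rho/4,\rho/2]$. Let $q\ge\|M\psi\|_{\Lambda_\rho}^2+\eta\|\psi\|^2$ be a form on the functions on a finite square containing $\Lambda_{\rho+1}$, with defect at most $d$ on $\Lambda_\rho$ and constant $P$.*

*Let $\mathcal B$ be a family of blocks in $\Lambda_\rho$. Each has a set of tests, taken from its gate vectors and the vectors $\delta_x$ of its core. Independently for different blocks, select a random subset of the tests, containing each given test with probability at least $\theta^4$. Put $q'=q+\sum_{y\text{ selected}}(y\cdot\psi)^2$.*

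*Then the following implication holds with probability at least $1-\eta$. If*
$$\psi(x)^2\le P\Big(q'(\psi)+\sum_{\substack{b\in\mathcal B\\ \operatorname{dist}(b,x)\le r}}\ \sum_{y\text{ test of }b}(y\cdot\psi)^2\Big)\tag{5.2}$$
*for all $\psi$ and all $x\in\partial\Lambda_{\rho'}$, $\rho'\in s\mathbb N\cap[\rho/4,\rho/2]$, then $q'$ has defect at most $\theta^{-6}r(d+1)/\rho$ on $\Lambda_{\rho/4}$ with constant $\theta^{-C}P^2$.*

*Proof.* Put $\gamma=(P|\Lambda_\rho|)^{-1}$. Starting from $q$, go through the blocks in order and add the selected terms with weight $\gamma$. Call a block *loose* if, at its turn, it has a test $y$ for which $\gamma(y\cdot\psi)^2$ exceeds the current form at some $\psi$. Adding such a term at least doubles the determinant of the form. So a loose block doubles the determinant with conditional probability at least $\theta^4$.

The final form is at most $q+4\gamma\|\psi\|^2_{\Lambda_\rho}$. Relative to $q$, the form $\gamma\|\psi\|^2_{\Lambda_\rho}$ has at most $|\Lambda_\rho|$ nonzero eigenvalues. All are at most $1/\eta$, and all but $d$ are at most $1/|\Lambda_\rho|$. Therefore the determinant grows by a factor at most $e^4(1+4/\eta)^d$. The number of doublings is at most $n_0=\lceil8(d+1)/\theta\rceil$. By the Chernoff bound, there are at most $3n_0\theta^{-4}$ loose blocks, except with probability $e^{-n_0/4}\le\eta$.

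There are at least $\rho/(5s)$ contours, and each block is within distance $r$ of at most $Cr/s$ of them. So some contour $\partial\Lambda_{\rho'}$ has at most $Crn_0\theta^{-4}/\rho$ loose blocks within distance $r$. Require all tests of these blocks to vanish. This imposes at most $\theta^{-6}r(d+1)/\rho$ linear conditions.

Every test of a block that is not loose satisfies $(y\cdot\psi)^2\le q'(\psi)/\gamma$. On the subspace just defined, (5.2) therefore gives $\|\psi\|^2_{\partial\Lambda_{\rho'}}\le CP^2|\Lambda_\rho|^3q'(\psi)$. Now apply (5.1). $\square$

We always use the lemma twice in succession. For $\rho\in16s\mathbb N$, start from
$$q(\psi)=\|M\psi\|^2_{\Lambda_\rho}+\eta\|\psi\|^2_{\Lambda_{2\rho}}.$$
By (5.1) it has defect at most $9\rho$ on $\Lambda_\rho$ with constant $T^2$. After one round the defect on $\Lambda_{\rho/4}$ is at most $10\theta^{-6}r$. After a second round the defect on $\Lambda_{\rho/16}$ is at most
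$$44\,\theta^{-12}r^2/\rho .\tag{5.3}$$
If this number is less than one, the defect is zero.

### 5.3. Observability from the ports

Choose multiples $\rho_1\in[\theta^{-14},2\theta^{-14}]$ and $\rho_2\in[\theta^{-42},2\theta^{-42}]$ of $16s$.

**Lemma 5.3.** *For almost every $E$ and all large $s$, with probability at least $1-2\theta$ every complex $\psi$ satisfies*
$$\|\psi\|^2_{\Lambda_{\rho_2/16}}\le\theta^{-C}\Big(\|M\psi\|^2_{\Lambda_{2\rho_2}}+\sum_{\text{ports }b\in\Lambda_{2\rho_2}}|y_b\cdot\psi|^2+\eta\|\psi\|^2_{\Lambda_{2\rho_2}}\Big).\tag{5.4}$$

*Proof.* It suffices to treat real $\psi$. Give each block one of two colours, independently and with equal probability.

*Step 1: observation from the sealed blocks.* Condition on $M^\circ$ and on the variables outside the cores and gates. Apply Lemma 5.2 to $M^\circ$, with $\rho=\rho_1$ and $r=s$. The tests of a block are all its gate vectors and all $\delta_x$ in its core. In round $j=1,2$, select all tests of the sealed blocks of colour $j$. In the second round, condition on the first and omit the blocks already selected. The selection probabilities are at least $\theta^2/2$.

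If $x$ lies on a contour, then $\delta_x$ is a test of its block, unless $x$ is a closed frame site in the site model. In that case $(M^\circ\psi)(x)=-E\psi(x)$, and $|E|\ge\theta$ for large $s$. Thus (5.2) holds. The number (5.3) is less than one.

On a sealed block, the norm of $(M^\circ-M)\psi$ is at most $CT$ times the $\ell^2$ norm of the values of its tests. On its core, $\psi=M\psi$. We conclude that
$$\|\psi\|^2_{\Lambda_{\rho_1/16}}\le\theta^{-C}\Big(\|M\psi\|^2_{\Lambda_{2\rho_1}}+\eta\|\psi\|^2_{\Lambda_{2\rho_1}}+\sum(y\cdot\psi)^2\Big),\tag{5.5}$$
where the sum runs over the gates of the sealed blocks in $\Lambda_{2\rho_1}$. On the event of Lemma 5.1, and outside a further event of probability $\theta^{-C}\eta$, this holds for all translates by $s\mathbb Z^2\cap\Lambda_{\rho_2}$.

*Step 2: observation from the ports.* Apply Lemma 5.2 to $M$, with $\rho=\rho_2$ and $r=3\rho_1$. In round $j$, let $\mathcal B$ consist of the sealed blocks and the ports of colour $j$. The tests are the gate vectors, and we select the open gates of the ports.

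Condition on $M$, the gate vectors, the family $\mathcal B$, and the ports of the other colour with their open gates. The operator $M$ does not distinguish a sealed block from a port, nor does it show which gate of a port is open. So the selections are conditionally independent, and each gate is selected with probability at least $\theta^3/2$.

The translates of (5.5) imply (5.2). The number (5.3) is again less than one, and (5.4) follows. $\square$

### 5.4. Proof of Theorem 2.3

Tile the plane by squares whose side is an odd multiple of $s$ between $\rho_2/32$ and $\rho_2/16$, with one tile centred at $a$. Call a tile with centre $x$ *good* if the translate of (5.4) to $x$ holds and $\Lambda_{3\rho_2}(x)$ does not meet $D$.

These events have bounded range of dependence, measured in tiles. Their failure probability tends to zero as $s\to\infty$, except for boundedly many tiles near the origin in the case of $\mathcal H_s^0$. By the Peierls argument, with probability at least $1-\sqrt\eta$ every connected cluster of bad tiles meeting $\Lambda_\ell(a)$ has fewer than $1/\theta$ tiles. Assume this.

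For $k\ge1$, take the square of tiles within tile distance $k\lceil2/\theta\rceil$ of the central tile. Let $U_k$ be its union with all bad clusters that meet or adjoin it. We consider only those $k$ for which $U_{k+1}\subset\Lambda_{\ell/2}(a)$. Every edge leaving $U_k$ ends in a good tile. The set $\Gamma_k$ of endpoints of these edges is at distance more than $3\rho_2$ from $a$ and from $\Gamma_{k\pm1}$.

Write the given operator as $\mathcal H=M-iYY^\top$ and put $\chi=(\mathcal H-i\eta)^{-1}y_a$. Taking imaginary parts gives
$$\|Y^\top\chi\|^2+\eta\|\chi\|^2=\operatorname{Im}(y_a\cdot\chi)\le1,$$
where the last inequality holds because $y_a$ is a column of $Y$. Let $f_k$ be the part of the left side coming from ports and sites outside $U_k$.

The same computation on the complement of $U_k$ identifies $f_k$ with the flux through the edges leaving $U_k$. So $f_k\le C\|\chi\|^2_{\Gamma_k}$. Near $\Gamma_k$ we have $M\chi=iYY^\top\chi+i\eta\chi$. Summing (5.4) over the good tiles along $\Gamma_k$ therefore gives, with $P=\theta^{-C}$ and $k\ge2$,
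$$f_{k+1}\le f_k\le C\|\chi\|_{\Gamma_k}^2\le P(f_{k-1}-f_{k+1}).$$

Thus $f_{k+1}\le(1+1/P)^{-1}f_{k-1}$. For $k=\lceil P\theta^{-2}\rceil$ we obtain $\|\chi\|_{\Gamma_k}\le\eta$. This $k$ is admissible if $c_2$ is a large enough absolute constant. The function $\psi=\mathbf 1_{U_k}\chi$ satisfies
$$\mathcal H\psi-y_a=i\eta\psi+[M,\mathbf 1_{U_k}]\chi ,$$
whose norm is at most $\sqrt\eta+C\eta\le2\sqrt\eta$. For $\mathcal H_s$ the construction is measurable and covariant. $\square$

## 6. Probabilistic estimates for the conductivity

### 6.1. Closing a port

Let $M$ be a finite real symmetric matrix and $Y$ a real matrix, whose columns we call ports. Put $\mathcal H=M-iYY^\top$. Taking imaginary parts shows that $Y^\top$ annihilates the kernels of $\mathcal H$ and $\mathcal H^*$. Hence $\mathcal H\psi=Yc$ is solvable for every $c$, and
$$Sc=c+2iY^\top\psi$$
is well defined. The matrix $S$ is symmetric. It is unitary because $\operatorname{Im}\langle\psi,M\psi\rangle=0$. For a function $\varphi$ on the ports, with values in $\mathbb R$ or $\mathbb R^2$, put
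$$Q(\mathcal H,\varphi)=\frac12\sum_{a,b}|S_{ab}|^2|\varphi(a)-\varphi(b)|^2 .$$

**Lemma 6.1** (cf. [19]). *Close a port $a$ by replacing $-iy_ay_a^\top$ with $-my_ay_a^\top$, where $m$ has law $\kappa$. The expectation of the new value of $Q$ is at most the old value.*

*Proof.* Let $S_0$ be the submatrix of $S$ on the other ports, and let $u$ be the column of $a$ without its diagonal entry. Closing the port imposes $c_a=\zeta\,(Sc)_a$, where $\zeta=(m-i)/(m+i)$ is uniform on the unit circle. If $u=0$, the new matrix is $S_0$. Otherwise it is
$$S'=S_0+\frac{\zeta}{1-\zeta S_{aa}}\,uu^\top .$$
The scalar factor has mean zero and mean square modulus $(1-|S_{aa}|^2)^{-1}=\|u\|^{-2}$. Hence
$$\mathbb E|S'_{bb'}|^2=|S_{bb'}|^2+|u_b|^2|u_{b'}|^2/\|u\|^2 .$$
Since a variance is at most the second moment about any point,
$$\frac1{2\|u\|^2}\sum_{b,b'}|u_b|^2|u_{b'}|^2|\varphi(b)-\varphi(b')|^2\le\sum_b|u_b|^2|\varphi(b)-\varphi(a)|^2 .$$
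The right side is the contribution of $a$ to the old value of $Q$. $\square$

### 6.2. Reduction to a finite square

We treat two pairs $(\mathcal H,\mathcal H')$ together.

- **Case I.** $\mathcal H=\mathcal H_{s,As}$ and $\mathcal H'=\mathcal H_{As}$. Here $L$ is the least integer $\ge8\ell^A$ for which $\Lambda_L$ is a union of blocks of side $As$.
- **Case II.** $\mathcal H=\mathcal H_s^0$ and $\mathcal H'=H-E-i\delta_0\delta_0^\top$. Here $L$ is the least integer $\ge4\ell^2$ for which $\Lambda_L$ is a union of blocks of side $s$.

In both cases $\mathcal H'$ results from undoing all modifications in the blocks of side $s$. Our choice of $B$ gives $\delta\le L^{-90}$ for large $s$, and $\eta$ is smaller than any fixed power of $1/L$.

Eliminate the complement of $\Lambda_L$ from the original operator $H-z$ by a Schur complement, and let $z\to E+i0$. For almost every $E$, almost surely, the boundary values exist and
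$$G(\cdot,\cdot\,;E+i0)|_{\Lambda_L}=(H_{\Lambda_L}-E-\Sigma)^{-1}.\tag{6.1}$$
The matrix $\Sigma$ is complex symmetric and supported on the outer layer of $\Lambda_L$. It does not depend on the cores and gates inside $\Lambda_L$. We have $\operatorname{Im}\Sigma=Y_\infty Y_\infty^\top$ with $Y_\infty$ real.

From now on $\mathcal H$ and $\mathcal H'$ denote their compressions to $\Lambda_L$, minus this $\Sigma$. The columns of $Y_\infty$ count as additional, *exterior* ports. Test functions $\varphi$ are deterministic, supported in $\Lambda_{L/2}$, bounded by $L$, and zero on the exterior ports. Thus $Q\le CL^4$. If the scattering matrix changes from $S$ to $S'$, then $Q$ changes by at most $CL^4\|S-S'\|$.

**Lemma 6.2.** *For almost every $E$ and all large $s$, with probability at least $1-CL^{-10}$,*
$$\|\mathcal H^{-1}\|\le L^{70},\qquad\|(\mathcal H')^{-1}\|\le L^{70}.\tag{6.2}$$
*Moreover,*
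$$\mathbb EQ(\mathcal H',\varphi)\le\mathbb EQ(\mathcal H,\varphi)+L^{-1}.\tag{6.3}$$

*Proof.* The weak $L^1$ estimate for Borel transforms gives $|\{E:|G(u,v;E+i0)|>t\}|\le C/t$. So the probability that the norm of (6.1) exceeds $L^{20}$ has integral over $E$ at most $CL^{-14}$. By the Borel–Cantelli lemma, for almost every $E$ it is at most $L^{-10}$ for all large $L$. Outside a further event of probability $CL^{-11}$, the Cauchy values of all interior ports satisfy $|m_a|\le L^{13}$. Assign the value $0$ to the extra port in Case II.

Close all interior ports of $\mathcal H$ with these values. Up to identity summands, the result is a Schur complement of $H_{\Lambda_L}-E-\Sigma$ perturbed by noise of norm at most $4\delta$. The eliminated cores are almost surely invertible, since $E$ is transcendental and the noise has a density. So the closed operator has an inverse of norm at most $2L^{20}$.

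If $\mathcal H\psi=f$, then
$$\|Y^\top\psi\|^2\le\|\psi\|\,\|f\|,\tag{6.4}$$
and comparison with the closed operator gives $\|\psi\|\le2L^{20}(\|f\|+CL^{13}\|Y^\top\psi\|)$. Hence $\|\psi\|\le CL^{66}\|f\|$. The same argument applies to $\mathcal H'$. This proves (6.2).

Given $\mathcal H$, the values $m_a$ at the ports of the construction with side $s$ are independent with law $\kappa$. Close these ports one by one. By Lemma 6.1, $\mathbb EQ$ does not increase. The resulting scattering matrix is that of $\mathcal H'$ plus noise of norm at most $4\delta$. On the event (6.2), the resolvent identity and (6.4) show that removing the noise changes it by at most $C\delta L^{70}\le L^{-10}$. The total error in $\mathbb EQ$ is at most $CL^{-6}$, which proves (6.3). $\square$

### 6.3. Proof of Theorem 2.4

Let $a\in\Lambda_{L/2}$ be a port, and let $\psi$ be any function with the two properties in Theorem 2.3. Its support does not meet that of $\Sigma$. By (6.2) and (6.4),
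$$\Big(\sum_{b\ne a}|S_{ba}-2i\,y_b\cdot\psi|^2\Big)^{1/2}\le4L^{35}\sqrt\eta .\tag{6.5}$$
With probability at least $1-CL^{-10}$, such functions exist and (6.5) holds for all these ports simultaneously.

If $\Lambda_\ell(a)$ does not meet $D$, we use the covariant function $\psi_a$ of $\mathcal H_s$. Otherwise we use Theorem 2.3 for $\mathcal H$ itself. In that case (6.5) shows that the unit vector $S_{\cdot a}$ is concentrated, up to a negligible error, on ports in $\Lambda_\ell(a)$. Put
$$\operatorname{Lip}_a\varphi=\max_{0<|b-a|_\infty\le\ell}\frac{|\varphi(b)-\varphi(a)|}{|b-a|}.$$
The symmetry of $S$ and the definition of $\sigma_s$ give
$$\mathbb EQ(\mathcal H,\varphi)\le\sum_{a\in s\mathbb Z^2\cap\Lambda_{L/2}}(\operatorname{Lip}_a\varphi)^2\Big(s^2\sigma_s+2\ell^2\,\mathbb P\{\Lambda_\ell(a)\cap D\ne\emptyset\}\Big)+L^{-1}.\tag{6.6}$$

*Case I.* Take $\varphi$ with values in $\mathbb R^2$ and an absolute Lipschitz constant, such that $\varphi(x)=x$ on $\Lambda_{L/4}$. The probability in (6.6) is at most $C\ell^2\theta^A\le C\ell^{-3}$. Hence
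$$\mathbb EQ(\mathcal H,\varphi)\le CL^2(\sigma_s+1).$$
Estimate (6.5) also holds for $\mathcal H'=\mathcal H_{As}$, whose range is $\ell^A\le L/8$. Keeping only the ports $a\in\Lambda_{L/8}$ gives
$$\mathbb EQ(\mathcal H',\varphi)\ge cL^2\sigma_{As}-1 .$$
The constants $c$ and $C$ are absolute. Together with (6.3), this proves (2.2).

*Case II.* Let $\varphi=1$ on $\Lambda_{3\ell}$ and $\varphi=0$ outside $\Lambda_{\ell^2}$. In between let
$$\varphi(x)=\frac{\log(\ell^2/|x|_\infty)}{\log(\ell/3)} .$$
Then $\operatorname{Lip}_a\varphi$ vanishes unless $2\ell\le|a|_\infty\le2\ell^2$. In that range it is at most $C/(|a|\log\ell)$, and $\Lambda_\ell(a)$ does not meet $D$. In two dimensions the sum of $s^2|a|^{-2}$ over this range is at most $C\log\ell$. So (6.6) yields
$$\mathbb EQ(\mathcal H,\varphi)\le C\sigma_s/\log\ell+L^{-1}.$$

The only ports of $\mathcal H'$ are the origin and the exterior ports. Write $G_0=G(0,0;E+i0)$. By (6.1) and the rank one formula, $S_{00}=(1+iG_0)/(1-iG_0)$. By unitarity,
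$$Q(\mathcal H',\varphi)=1-|S_{00}|^2=\frac{4\operatorname{Im}G_0}{|1-iG_0|^2}.$$
Now (6.3) proves (2.3). $\square$

### 6.4. Proof of Theorem 2.1

Choose an odd $A>\max\{5c_2,2c_3\}$, and then $B=100Ac_2$. For almost every $E$ there is an odd $s_0$ such that Theorem 2.4 applies to all $s_j=A^js_0$. By (2.2),
$$\sigma_{s_j}\le(2c_3)^j(\sigma_{s_0}+1).$$
At block size $s_j$ we have $\log\ell=c_1c_2s_0A^j$. Since $A>2c_3$, the right side of (2.3) tends to zero as $j\to\infty$. Its left side does not depend on $j$. Hence $\operatorname{Im}G(0,0;E+i0)=0$ almost surely.

By translation invariance and Fubini's theorem, almost surely $\operatorname{Im}G(u,u;E+i0)=0$ for all $u$ and almost all $E$. So the spectral measure of every $\delta_u$ is singular, and $H$ has no absolutely continuous spectrum. The statement for $u\ne v$ follows from the positivity of the matrix $\operatorname{Im}G$. $\square$
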